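\documentclass[10pt,twoside,leqno]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{ex}{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Bernoulli potentials and hopping of infinite range]{Localisation for the one-dimensional Anderson--Bernoulli model with hopping of infinite range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We ask whether an independent, identically distributed potential on $\Z$ with a singular law, such as a Bernoulli law, still localises all states when the hopping has infinite range. For every real symmetric, exponentially decaying hopping we prove that it does so at weak disorder, on the whole spectrum and for every non-trivial law. The same holds at every strength of disorder if the hopping decays like a Gaussian. For hopping with a rational symbol and a finitely valued potential the spectrum is pure point at every strength of disorder. All three results follow from one theorem, which gives exponential dynamical localisation in expectation wherever an exponentially conjugated operator is uniformly invertible.
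\end{abstract}

\maketitle
\noindent{\bf AMS(MOS) Subject Classifications: 47B80, 82B44, 37H15, 47A10}

\section{Introduction}\label{sec:1}

The spectral type of the Anderson model
\begin{equation}\label{eq:nn}
 (H_\omega u)_n=u_{n+1}+u_{n-1}+\omega_nu_n,\qquad n\in\Z,
\end{equation}
is completely understood. If the $\omega_n$ are bounded, independent and identically distributed, and not constant, then almost surely the spectrum is pure point and the eigenfunctions decay exponentially. Kunz and Souillard \cite{KS} proved this for laws with a suitable density, and Carmona, Klein and Martinelli \cite{CKM} for arbitrary laws. Shorter proofs are given in \cite{Bucaj,JZ}, and Ge and Zhao \cite{GZ} obtained exponential dynamical localisation in expectation. On a strip, singular laws were treated by Klein, Lacroix and Speis \cite{KLS}, using the results of Goldsheid and Margulis \cite{GM} on Lyapunov exponents. These treatments of singular laws all rest on the fact that solutions are propagated by products of independent matrices.

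Now replace (\ref{eq:nn}) by
\begin{equation}\label{eq:H}
 (H_\omega u)_n=\sum_{k\in\Z}t_ku_{n+k}+\omega_nu_n ,
\end{equation}
where infinitely many of the hopping amplitudes $t_k$ may be non-zero. However fast they decay, the transfer matrices are in general lost. When the law has a density one can average over the potential instead. Aizenman and Molchanov \cite{AM} proved localisation in this way at large disorder and at extreme energies; for one-dimensional results see Jak\v{s}i\'c and Molchanov \cite{JM}. For a uniformly distributed potential and hopping $|k|^{-r}$ with $r>3/2$, Jiang and Shi have recently reached every strength of disorder; see the account in \cite{JS}.

For a Bernoulli potential and general hopping of infinite range, neither tool is available. The work closest to ours is that of Liu, Shi and Zhang \cite{LSZ}, who study localisation for this model in conjunction with unique continuation. That route to Bernoulli localisation was opened by Bourgain and Kenig \cite{BK} for energies near a spectral edge. We know of no earlier result which covers the whole spectrum for a Bernoulli law and a non-rational symbol $\sum t_kz^k$.

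In this paper we extend the theorem of Carmona, Klein and Martinelli to (\ref{eq:H}), on the whole spectrum and for every non-trivial bounded law, in two regimes. The first is that of arbitrary exponentially decaying hopping and weak disorder (Theorem \ref{thm:weak}). The second is that of arbitrary disorder and hopping which is $O(|k|^{-\alpha|k|})$ for some $\alpha>2$ (Theorem \ref{thm:gauss}). For rational symbols and finitely valued potentials we also obtain pure point spectrum at every disorder (Theorem \ref{thm:rat}). These are consequences of a general criterion, Theorem \ref{thm:main}. We do not settle the case of general exponentially decaying hopping at large disorder, nor that of power-law hopping.

The proof uses two resolvents, acting in spaces with opposite exponential weights. Their difference has finite rank, and its range is a symplectic space of solutions which takes the place of the space of Cauchy data. This space depends on the whole potential, so there is no product of independent matrices. However, changing the potential at one site acts on it by a transvection, and no non-zero solution is fixed by the transvections of all sites. These two facts give both the positivity of the Lyapunov exponents and the large deviation estimate that we need.

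Several ingredients come from elsewhere. Finite-dimensional reductions of nonlocal equations in weighted spaces are used by Faye and Scheel \cite{FS}, and a symplectic structure for quasi-periodic operators of infinite range appears in the work of Ge and Jitomirskaya \cite{GJ}. We rely on Ledrappier's invariance principle \cite{Led}, combined with holonomies in the manner of Bonatti, G\'omez-Mont and Viana \cite{BGV} and Avila and Viana \cite{AV}; see \cite{ADZ} for an application of this method to Schr\"odinger operators. The use of negative moments goes back to Le Page \cite{LP}, and the elimination of double resonances follows the pattern of \cite{BS,Bucaj,JZ}.

\section{Background theory of weighted resolvents and solution spaces}\label{sec:2}

The following hypotheses remain in force for the rest of the paper.
\begin{enumerate}
\item The $t_k$ are real, $t_{-k}=t_k$, and $|t_k|\le Ce^{-\kappa|k|}$ for some $\kappa>0$. The symbol $a(z)=\sum_kt_kz^k$ is not constant.
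\item The $\omega_n$ are independent with a common law $\mu$, whose support $\cA\subset\R$ is compact and contains at least two points.
\end{enumerate}
We give $\Omega=\cA^\Z$ the product topology and the measure $\PP=\mu^\Z$. Put $(Su)_n=u_{n+1}$ and $(\sigma\omega)_n=\omega_{n+1}$. We also write $\omega$ for the operator of multiplication by $\omega_n$, so that $H_\omega=a(S)+\omega$ in $\ell^2=\ell^2(\Z)$.

\begin{defn}\label{def:adm}
A real number $E_0$ is \emph{admissible} if there is $\rho>1$ with the following properties. The function $a$ continues meromorphically to a neighbourhood of the annulus $\rho^{-1}\le|z|\le\rho$, with no poles on its boundary, and the operators
\[ a(\rho S)+\omega-E_0,\qquad\omega\in\Omega, \]
have uniformly bounded inverses in $\ell^2$.
\end{defn}

Here $a(\rho S)$ is defined by the functional calculus of the unitary operator $S$. Admissibility does not mean that $E_0$ lies outside the spectrum: for (\ref{eq:nn}) every energy is admissible, as one sees by taking $\rho$ large.

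Fix an admissible $E_0$, a corresponding $\rho$, and a compact interval $I_0$ centred at $E_0$ on which the inverses exist and remain uniformly bounded. Positive constants $c,C$ may change from line to line, but never depend on $\omega$, on $E\in I_0$ or on a position in $\Z$. Sequences are real unless the spectral theorem is being used.

The poles of $a$ in the annulus avoid the unit circle and are invariant under conjugation and inversion. Let $z_1,\dots,z_l$ be those outside the unit circle, repeated by multiplicity, and set
\[ q(z)=\prod_{i=1}^l\bigl(z+z^{-1}-z_i-z_i^{-1}\bigr),\qquad p=aq . \]
If there are no poles then $q=1$, which is the only case needed for Theorems \ref{thm:weak} and \ref{thm:gauss}. The functions $p$ and $q$ have no common zero. Their Laurent coefficients are real, even in $k$ and $O(\rho_1^{-|k|})$ for some $\rho_1>\rho$. Define
\[ P=p(S),\qquad Q=q(S),\qquad L=L_{\omega,E}=P+(\omega-E)Q . \]
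In $\ell^2$ the operator $Q$ is invertible and $L=(H_\omega-E)Q$.

We shall work in the spaces
\[ X_\pm=\{v\mid(\rho^{\mp n}v_n)\in\ell^2\},\qquad X=X_++X_-,\qquad Y=X_+\cap X_- . \]
Thus elements of $X_+$ decay on the left and may grow on the right. On $X$ we use the equivalent norms
\[ \|v\|_j^2=\sum_n\rho^{-2|n-j|}v_n^2,\qquad j\in\Z, \]
which satisfy $\|v\|_j\le\rho^{|j-k|}\|v\|_k$. The operators $P$, $Q$ and $L$ are bounded in all four spaces. Writing $\langle v,w\rangle=\sum v_nw_n$, we have the Green formula
\begin{equation}\label{eq:green}
 \langle Lv,Qw\rangle=\langle Qv,Lw\rangle\qquad\mbox{for $(v,w)$ in $X_+\times X_-$ or in $Y\times X$.}
\end{equation}

In $X_+$ the operator $L$ is unitarily equivalent to $(a(\rho S)+\omega-E)q(\rho S)$, so it has a uniformly bounded inverse $R_+$. The reflection $n\mapsto-n$ preserves $\Omega$, $\PP$, $P$ and $Q$, and therefore $L$ also has a uniformly bounded inverse $R_-$ in $X_-$. By the resolvent identity and dominated convergence, $R_\pm$ are strongly continuous in $(\omega,E)$.

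\begin{defn}
The \emph{solution space} is $V_\omega=V_{\omega,E}=\{v\in X\mid Lv=0\}$.
\end{defn}

Note that $SV_\omega=V_{\sigma\omega}$ and $V_\omega\cap X_\pm=\{0\}$. Let $\chi_j$ be the characteristic function of $[j,\infty)$.

\begin{lem}\label{lem:V}
The spaces $V_{\omega,E}$ form a continuous vector bundle of finite, constant dimension over $\Omega\times I_0$. There is an integer $n_0$ such that, for all $v\in V_{\omega,E}$,
\begin{equation}\label{eq:cut}
 \|L\chi_jv\|_{\ell^2}\le C\|v\|_j,\qquad \|v\|_0^2\le2\sum_{|n|<n_0}v_n^2 .
\end{equation}
\end{lem}

\begin{proof}
Let $K=L\chi_0-\chi_0L$. Its entry $K_{nk}$ vanishes unless exactly one of $n,k$ is negative, so $|K_{nk}|\le C\rho_1^{-|n|-|k|}$. Hence $K:X\to Y$ is compact. It involves only finitely many of the $\omega_n$ and is norm continuous in $(\omega,E)$. It follows that
\[ \Pi=(R_+-R_-)K \]
is a compact operator in $X$ which is norm continuous in $(\omega,E)$. Clearly $L\Pi=0$. If $v\in V_\omega$ then $Kv=L\chi_0v=-L(1-\chi_0)v$, whence $\Pi v=\chi_0v+(1-\chi_0)v=v$. So $\Pi$ is a projection onto $V_\omega$, and its rank is finite and locally constant. The rank is invariant under $\sigma$, which has a dense orbit, and $I_0$ is connected. The rank is therefore constant.

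The first inequality in (\ref{eq:cut}) is the boundedness of $K$, translated to $j$. The second holds because the unit spheres of all the $V_{\omega,E}$ together form a compact subset of $X$.
\end{proof}

Given $v,w\in V_\omega$, choose a splitting $v=v_++v_-$ with $v_\pm\in X_\pm$. Then $Lv_+=-Lv_-$ lies in $Y$, and we put
\[ [v,w]=\langle Lv_+,Qw\rangle . \]
Two choices of $v_+$ differ by an element of $Y$, so by (\ref{eq:green}) the choice does not matter. In particular $[Sv,Sw]=[v,w]$. The solution
\[ \xi=\xi_\omega=(R_+-R_-)\delta_0\in V_\omega \]
represents observation at the origin, in the sense that
\begin{equation}\label{eq:xi}
 [\xi,w]=(Qw)_0,\qquad w\in V_\omega .
\end{equation}

\begin{lem}\label{lem:symp}
The operator $Q$ is injective on $V_\omega$, and $[\cdot,\cdot]$ is a symplectic form. For every $j$,
\begin{equation}\label{eq:nondeg}
 c\|v\|_j\le\sup\bigl\{|[v,w]|\;\big|\;w\in V_\omega,\ \|w\|_j\le1\bigr\}\le C\|v\|_j .
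\end{equation}
\end{lem}

\begin{proof}
If $Lw=Qw=0$ then $Pw=0$. The kernel of $Q$ is finite-dimensional and invariant under $S$, and the eigenvalues of $P$ on it are the values of $p$ at the zeros of $q$. None of these vanishes, so $w=0$.

Splitting $w$ as well as $v$ and using (\ref{eq:green}), we find
\[ [v,w]=-\langle Lv_-,Qw_+\rangle+\langle Lv_+,Qw_-\rangle
 =-\langle Qv_-,Lw_+\rangle+\langle Qv_+,Lw_-\rangle=-[w,v]. \]
If $[v,w]=0$ for all $v$, then (\ref{eq:xi}) and its translates give $Qw=0$, so the form is non-degenerate. Since $[v,w]=\langle Kv,Qw\rangle$ is continuous on the bundle, compactness gives (\ref{eq:nondeg}) for $j=0$, and translation gives it for all $j$.
\end{proof}

We write $\dim V_\omega=2m$. A subspace of dimension $m$ on which the form vanishes is called Lagrangian.

Next we compare the solution spaces of two potentials $\omega$ and $\omega'$ at the same energy, using primes for objects attached to $\omega'$. Define
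\[ h^-v=v-R'_+(\omega'-\omega)Qv,\qquad h^+v=v-R'_-(\omega'-\omega)Qv,\qquad v\in V_\omega, \]
the first when $\omega_n=\omega'_n$ for all sufficiently negative $n$, the second when $\omega_n=\omega'_n$ for all sufficiently positive $n$.

\begin{lem}\label{lem:hol}
The maps $h^\pm$ are symplectic isomorphisms from $V_\omega$ to $V_{\omega'}$ and commute with $S$. For each sign, the map from $\omega$ to $\omega'$ followed by the map from $\omega'$ to $\omega''$ is the map from $\omega$ to $\omega''$. If $\omega_n=\omega'_n$ for all $n<j$, then
\begin{equation}\label{eq:hol}
 c\|v\|_j\le\|h^-v\|_j\le C\|v\|_j ,
\end{equation}
and $h^-v$ is continuous in $(\omega,\omega',E,v)$ on the set of such pairs. The reflected statements hold for $h^+$.
\end{lem}

\begin{proof}
Since $L'v=(\omega'-\omega)Qv\in X_+$, the vector $h^-v$ is the unique element of $V_{\omega'}$ which differs from $v$ by an element of $X_+$. This description gives the composition rule, hence invertibility, and also commutation with $S$. Continuity and the upper bound in (\ref{eq:hol}) are read off from the formula, after translating $j$ to $0$. The lower bound is the upper bound for the inverse.

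Let $v'=h^-v$ and $w'=h^-w$. Take $v_-=(1-\chi_k)v$, with $k$ so negative that $(\omega'-\omega)Qv_-=0$. Then $L'v_-=Lv_-$, and $v_-$ may be used in the splitting of both $v$ and $v'$. By (\ref{eq:green}),
\[ [v',w']-[v,w]=-\langle L'v_-,Q(w'-w)\rangle=\langle Qv_-,(\omega'-\omega)Qw\rangle=0 .\qedhere \]
\end{proof}

When the potentials differ at a single site, both maps are defined, and they disagree in a very specific way.

\begin{lem}\label{lem:trans}
Suppose that $\omega'-\omega=s\delta_0$ with $s\ne0$, and let $G=(h^+)^{-1}h^-$. Then there is a real $\theta\neq0$ such that
\[ Gv=v+\theta[\xi,v]\,\xi,\qquad v\in V_\omega . \]
\end{lem}

\begin{proof}
By (\ref{eq:xi}) we have $h^-v-h^+v=-s[\xi,v]\xi'$. Thus $Gv=v-s[\xi,v]\zeta$, where $\zeta=(h^+)^{-1}\xi'$. If $\xi=0$ there is nothing more to prove, so suppose $\xi\ne0$. The map $G$ is symplectic and fixes every $w$ with $[\xi,w]=0$. Hence $[\zeta,w]=0$ for all such $w$, and $\zeta$ is a multiple of $\xi$.

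It remains to exclude $\xi'=0$. In that case $(Qw)_0=0$ for all $w\in V_{\omega'}$, so $V_{\omega'}\subseteq V_\omega$. The dimensions are equal, so the spaces coincide, and then (\ref{eq:xi}) gives $\xi=0$.
\end{proof}

\section{Can a Lyapunov exponent vanish?}\label{sec:3}

In this section we assume $m\ge1$ and take $E=E_0$ unless we say otherwise. The maps $S:V_\omega\to V_{\sigma\omega}$ form a linear cocycle which is bounded together with its inverse, and $\|S^jv\|_0=\|v\|_j$. Let $W^s_\omega$ and $W^{cs}_\omega$ consist of those $v\in V_\omega$ for which
\[ \limsup_{j\to+\infty}|j|^{-1}\log\|v\|_j \]
is negative and non-positive respectively. Define $W^u_\omega$ and $W^{cu}_\omega$ in the same way with $j\to-\infty$, and put $W^c_\omega=W^{cs}_\omega\cap W^{cu}_\omega$. By (\ref{eq:hol}), $h^+$ preserves $W^s$ and $W^{cs}$, while $h^-$ preserves $W^u$ and $W^{cu}$.

By Oseledets' theorem, for almost every $\omega$ these spaces have fixed dimensions and
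\begin{equation}\label{eq:osel}
 V_\omega=W^s_\omega\oplus W^c_\omega\oplus W^u_\omega,\quad W^{cs}_\omega=W^c_\omega\oplus W^s_\omega,\quad W^{cu}_\omega=W^c_\omega\oplus W^u_\omega .
\end{equation}
Letting $j\to\pm\infty$ in $|[v,w]|\le C\|v\|_j\|w\|_j$, we see that $[W^s,W^{cs}]=0$ and $[W^u,W^{cu}]=0$. Consequently the form is non-degenerate on $W^c_\omega$, and $\dim W^s_\omega=\dim W^u_\omega$.

We shall use the following case of the invariance principle.

\begin{prop}[Ledrappier \cite{Led}; see also \cite{AV}]\label{prop:led}
Let $B:\Omega\to GL(d,\R)$ be measurable, with $B$ and $B^{-1}$ bounded, and let $B(\omega)$ depend only on $(\omega_n)_{n\ge0}$. Suppose that all Lyapunov exponents of $B$ over $(\sigma,\PP)$ are equal. If $(\nu_\omega)$ is a measurable family of probability measures on the projective space of $\R^d$ with $B(\omega)_*\nu_\omega=\nu_{\sigma\omega}$ almost everywhere, then $\nu_\omega$ agrees almost everywhere with a function of $(\omega_n)_{n\ge0}$.
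\end{prop}

\begin{thm}\label{thm:lyap}
Almost surely $W^c_\omega=\{0\}$. Thus the cocycle has $m$ positive and $m$ negative Lyapunov exponents.
\end{thm}

\begin{proof}
Suppose not. The Markov--Kakutani theorem provides a measurable family of probability measures $\nu_\omega$ on the projective spaces of the $W^c_\omega$ with $S_*\nu_\omega=\nu_{\sigma\omega}$. Through the identifications $W^c=W^{cs}/W^s$ and $W^c=W^{cu}/W^u$, the maps $h^+$ and $h^-$ induce maps $\bar h^+$ and $\bar h^-$ between the spaces $W^c$.

Replace all entries of $\omega$ with $n<0$ by a fixed element of $\cA$, and use $h^+$ to carry $W^{cs}_\omega/W^s_\omega$ to the corresponding quotient for the new potential. In measurable orthonormal bases of the latter quotients, $S$ becomes a matrix which depends only on $(\omega_n)_{n\geq0}$. This matrix and its inverse are bounded, and all its exponents are zero. Proposition \ref{prop:led} therefore applies. It applies equally to $S^{-1}$ on $W^{cu}/W^u$, with left and right exchanged. We obtain a $\sigma$-invariant set $\Omega_1$ of full measure, on which (\ref{eq:osel}) holds, such that $\bar h^\pm_*\nu_\omega=\nu_{\omega'}$ whenever $\omega,\omega'\in\Omega_1$ and the map is defined.

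By Fubini's theorem and hypothesis (2), for almost every $\omega\in\Omega_1$ there is an $\omega'\in\Omega_1$ which differs from $\omega$ at $0$ and nowhere else. Then $\nu_\omega$ is invariant under $\bar G=(\bar h^+)^{-1}\bar h^-$. To compute $\bar G$, write $\xi=\xi^s+\xi^c+\xi^u$ according to (\ref{eq:osel}). For $v\in W^c_\omega$ there is $x\in W^u_\omega$ with $h^-(v+x)\in W^c_{\omega'}$. Then $G(v+x)$ lies in $W^{cs}_\omega$, and its component in $W^c_\omega$ is $\bar Gv$. By Lemma \ref{lem:trans},
\[ G(v+x)=v+x+y\xi,\qquad y=\theta[\xi,v+x]. \]
Hence $x=-y\xi^u$, and
\[ \bar Gv=v+y\xi^c,\qquad y\bigl(1+\theta[\xi,\xi^u]\bigr)=\theta[\xi^c,v]. \]

Suppose that $\xi^c\neq0$. The right hand side of the last equation is then non-zero for some $v$, so the bracket on the left is non-zero. Thus for some $\theta'\ne0$,
\[ \bar G^kv=v+k\theta'[\xi^c,v]\,\xi^c,\qquad k\in\Z . \]
A direction with $[\xi^c,v]\ne0$ is not recurrent under $\bar G$. By Poincar\'e's recurrence theorem, $\nu_\omega$ is carried by the directions with $[\xi^c,v]=0$. This conclusion is trivially true if $\xi^c=0$.

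Now $[\xi^c,v]=[\xi,v]=(Qv)_0$ for $v\in W^c_\omega$. Since the family $\nu_\omega$ is invariant, almost every $\nu_\omega$ is carried by directions with $(Qv)_j=0$ for all $j\in\Z$. By Lemma \ref{lem:symp} there are no such directions.
\end{proof}

We need a version of this theorem which is quantitative and uniform in the past. Fix an element of $\cA$, and let $\omega^{(j)}$ be obtained by substituting it for all $\omega_n$ with $n\ge j$. For $v\in V_\omega$ put
\[ |v|_j=\|h^-v\|_j,\qquad\mbox{where }h^-:V_\omega\to V_{\omega^{(j)}} . \]
By (\ref{eq:hol}), $|v|_j$ and $\|v\|_j$ are uniformly comparable. When solution spaces are identified by $h^-$, the norm $|\cdot|_j$ depends only on $(\omega_n)_{n<j}$.

A \emph{state} is a pair $x=(\omega^{(0)},F)$ in which $F$ is a Lagrangian subspace of $V_{\omega^{(0)}}$. The states form a compact metric space. Given a state, draw $\omega_0,\omega_1,\dots$ independently with law $\mu$, let $F_\omega=h^-F\subset V_\omega$, and put
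\[ \Phi_n=\log\min\bigl\{|v|_n/|v|_0\;\big|\;0\ne v\in F_\omega\bigr\}. \]
Let $x_n$ be the state associated in the same way with $(\sigma^n\omega,S^nF_\omega)$. Then $x_{n+1}$ is a continuous function of $(x_n,\omega_n)$, so $(x_n)$ is a Feller Markov chain. We write $\PP_x$ and $\EE_x$ for its law and expectation, and $\tau$ for its time shift. For $n,k\ge1$,
\begin{equation}\label{eq:super}
 |\Phi_n|\le Cn,\qquad\Phi_{n+k}\ge\Phi_n+\Phi_k\circ\tau^n .
\end{equation}

\begin{lem}\label{lem:transv}
If the chain is started from a stationary distribution, then almost surely $F_\omega\cap W^s_\omega=\{0\}$.
\end{lem}

\begin{proof}
The law of $(\omega,F_\omega)$ is invariant under the bijection $(\sigma,S)$, and therefore $\omega$ has law $\PP$. The function $d=\dim(F_\omega\cap W^s_\omega)$ is invariant. Put $\bar d(x)=\EE_xd$. By the Markov property and martingale convergence, $\bar d(x_n)\to d$ in $L^1$. By stationarity the $L^1$ distance between these two does not depend on $n$. Hence $d=\bar d(x_0)$ almost surely.

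It follows that, almost surely, we can change $\omega_0$ to a different value without changing $d$. The new subspaces are $h^-F_\omega$ and $h^+W^s_\omega$, so
\begin{equation}\label{eq:dim}
 \dim(GF_\omega\cap W^s_\omega)=\dim(F_\omega\cap W^s_\omega).
\end{equation}
Suppose that some $v\in F_\omega\cap W^s_\omega$ has $[\xi,v]\ne0$. Let $w\in F_\omega$ satisfy $Gw\in W^s_\omega$. The form vanishes on $F_\omega$ and on $W^s_\omega$, so
\[ 0=[Gw,v]=\theta[\xi,w][\xi,v]. \]
Thus $[\xi,w]=0$ and $Gw=w$. This shows that $GF_\omega\cap W^s_\omega$ is a subspace of $F_\omega\cap W^s_\omega$ which omits $v$, contradicting (\ref{eq:dim}).

Almost surely, then, $(Qv)_0=0$ for all $v\in F_\omega\cap W^s_\omega$. By invariance the same holds at every site, and Lemma \ref{lem:symp} gives $v=0$.
\end{proof}

\begin{thm}\label{thm:ldt}
There are $\beta\in(0,\log\rho]$ and a compact interval $I_1\subseteq I_0$ centred at $E_0$ such that, for all $E\in I_1$, all states $x$ at energy $E$ and all $n\ge1$,
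\[ \PP_x(\Phi_n<\beta n)\le Ce^{-cn}. \]
\end{thm}

\begin{proof}
The functions $\phi_n(x)=\EE_x\Phi_n$ are continuous. We claim that $\min\phi_\ell>1$ at $E=E_0$ for some $\ell$. Otherwise choose states $y_n$ with $\phi_n(y_n)\le1$. Average the laws of $x_0,\dots,x_{n-1}$ for the chain started at $y_n$, and let $\eta$ be a weak limit point of these averages. It is stationary. For fixed $\ell$, divide $[0,n]$ into blocks of length $\ell$ with each of the $\ell$ possible offsets. Then (\ref{eq:super}) gives
\[ \ell\,\Phi_n\ge\sum_{i=0}^{n-\ell}\Phi_\ell\circ\tau^i-C\ell^2 . \]
Taking expectations and dividing by $n$, we obtain $\int\phi_\ell\,d\eta\le0$ for every $\ell$.

On the other hand, by Theorem \ref{thm:lyap} and Lemma \ref{lem:transv}, for the chain started from $\eta$ the space $F_\omega$ is almost surely the graph of a linear map from $W^u_\omega$ to $W^s_\omega$. Hence $\liminf\Phi_\ell/\ell$ is at least the smallest positive Lyapunov exponent. Fatou's lemma yields a contradiction and proves the claim.

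By continuity and compactness, $\min\phi_\ell>1$ for all $E$ in some interval $I_1$ about $E_0$. Since $\Phi_\ell$ is bounded, for small $s>0$ we have $\EE_xe^{-s\Phi_\ell}\le1-s/2$ for all $x$ and all $E\in I_1$. The Markov property and (\ref{eq:super}) now give $\EE_xe^{-s\Phi_n}\le Ce^{-2s\beta n}$ for a sufficiently small $\beta>0$. Chebyshev's inequality completes the proof.
\end{proof}

\section{Can a solution be large at two distant sites?}\label{sec:4}

We continue to assume $m\geq 1$. Fix an integer $M$ with $\beta M\ge\beta+\log\rho$, and put $\Lambda=(M+1)\log\rho$. Let $\cB(k,n,E)$ be the event that some non-zero $v\in V_{\omega,E}$ satisfies
\begin{equation}\label{eq:bad}
 \max\bigl(|v|_{k-Mn},|v|_{k+n}\bigr)\le e^{\beta n/2}|v|_k .
\end{equation}
This is a closed condition on $(\omega,E)$, and it involves only the $\omega_j$ with $j<k+n$.

\begin{lem}\label{lem:bad}
For $E\in I_1$ we have $\PP\bigl(\cB(k,n,E)\mid\omega_j,\ j<k-Mn\bigr)\le Ce^{-cn}$.
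\end{lem}

\begin{proof}
We may assume that $n$ is large. Having fixed the $\omega_j$ with $j<k-Mn$, choose a Lagrangian subspace for the potential $\omega^{(k-Mn)}$ and let $F\subset V_\omega$ be its image under $h^-$. Apply Theorem \ref{thm:ldt} at the times $k-Mn$ and $k$. With conditional probability at least $1-Ce^{-cn}$, all $w\in F$ satisfy
\begin{equation}\label{eq:grow}
 |w|_k\ge e^{\beta Mn}|w|_{k-Mn},\qquad|w|_{k+n}\ge e^{\beta n}|w|_k .
\end{equation}
Suppose that this is so and that $v$ satisfies (\ref{eq:bad}) with $|v|_k=1$. Put $\epsilon=e^{\beta n/2-\beta Mn}$. By (\ref{eq:nondeg}) at the site $k-Mn$, we have $|[v,w]|\le C\epsilon|w|_k$ for $w\in F$. Extend this functional from $F$ to $V_\omega$ without increasing its norm. By (\ref{eq:nondeg}) at the site $k$, the extension is $[v_1,\cdot]$ for some $v_1$ with $|v_1|_k\le C\epsilon$. As $F$ is Lagrangian, $v-v_1\in F$. Therefore
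\[ |v|_{k+n}\ge e^{\beta n}(1-C\epsilon)-C\rho^n\epsilon . \]
Since $\rho^n\epsilon\le e^{-\beta n/2}$, this contradicts (\ref{eq:bad}). So (\ref{eq:grow}) excludes $\cB(k,n,E)$.
\end{proof}

\begin{lem}\label{lem:stable}
Let $n$ be sufficiently large, let $E,E'\in I_1$ satisfy $|E-E'|\le e^{-\Lambda n}$, and suppose that $\omega\notin\cB(k,n,E')$. Then every $v\in V_{\omega,E}$ satisfies
\[ \|v\|_k\le e^{-\beta n/4}\max\bigl(\|v\|_{k-Mn},\|v\|_{k+n}\bigr). \]
\end{lem}

\begin{proof}
With $R_\pm$ taken at energy $E'$, the sequence
\[ v'=v+(E'-E)\bigl(R_+\chi_kQv+R_-(1-\chi_k)Qv\bigr) \]
belongs to $V_{\omega,E'}$, and $\|v'-v\|_k\le Ce^{-\Lambda n}\|v\|_k$. Hence $\|v'-v\|_j\le C\rho^{-n}\|v\|_k$ for $|j-k|\le Mn$. If $v\neq0$ then $v'\ne0$, so (\ref{eq:bad}) fails for $v'$. The maximum in the statement is therefore at least $ce^{\beta n/2}\|v\|_k$.
\end{proof}

Let $I$ be the closed interval centred at $E_0$ with half the length of $I_1$. The next result controls all energies in $I$ simultaneously. It is trivially true when $m=0$, with $I=I_0$.

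\begin{prop}\label{prop:two}
There are $\delta>0$ and events $\cE_N$, $N\in\Z$, with $\PP(\cE_N)\le Ce^{-\delta|N|}$, which have the following property. If $\omega\notin\cE_N$, $E\in I$, and $v\in V_{\omega,E}$ satisfies $\|v\|_j\le1+|j|$ for all $j$, then
\[ \min\bigl(\|v\|_0,\|v\|_N\bigr)\le e^{-\delta|N|}. \]
\end{prop}

\begin{proof}
By reflection, and by increasing $C$, we may suppose that $N$ is large and positive. Choose an integer $r$ with $cr\ge\Lambda+1$, where $c$ is the constant of Lemma \ref{lem:bad}, and put
\[ n=\Bigl\lfloor\frac N{4r(M+1)}\Bigr\rfloor,\qquad k_i=i(M+1)n,\quad i=1,\dots,r . \]

We first find sites on both sides of the origin at which $v$ is small. Since $k_i+n=k_{i+1}-Mn$, successive conditioning shows that for fixed $E'$ the events $\cB(k_i,n,E')$ all occur with probability at most $Ce^{-crn}$. Let $E'$ run through an $e^{-\Lambda n}$-net in $I$ with at most $Ce^{\Lambda n}$ points. Outside an event of probability $Ce^{-n}$, at least one of these $r$ events fails for each point of the net. Lemma \ref{lem:stable} then provides $k_+\in[n,N/4]$, and the reflected argument provides $k_-\in[-N/4,-n]$, such that
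\[ \|v\|_{k_\pm}\le(1+N)e^{-\beta n/4}. \]

If $\|v\|_0\le e^{-\beta n/8}$ we have finished, so assume the contrary. Put $\psi=Q(\chi_{k_-}-\chi_{k_+})v$. This sequence is supported in $[-N/3,N/3]$. By (\ref{eq:cut}) and the invertibility of $Q$ in $\ell^2$,
\[ \|(H_\omega-E)\psi\|_{\ell^2}=\|L(\chi_{k_-}-\chi_{k_+})v\|_{\ell^2}\le CNe^{-\beta n/4},\qquad\|\psi\|_{\ell^2}\ge ce^{-\beta n/8}. \]
Hence the compression of $H_\omega$ to $[-N/3,N/3]$ has an eigenvalue $E'\in I_1$ with $|E-E'|\le e^{-\beta n/10}$.

Finally let $n'=\lfloor\beta n/(10\Lambda)\rfloor$. Then $n'\le n$, so $N-Mn'>N/3$. The compression has at most $N$ eigenvalues, and they are determined by the $\omega_j$ with $j<N-Mn'$. By Lemma \ref{lem:bad}, outside an event of probability $CNe^{-cn'}$, the event $\cB(N,n',E')$ fails for every such eigenvalue in $I_1$. Lemma \ref{lem:stable} gives
\[ \|v\|_N\le(1+2N)e^{-\beta n'/4}. \]
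The discarded events do not depend on $E$ or $v$, and both $n$ and $n'$ are comparable with $N$.
\end{proof}

\begin{thm}\label{thm:main}
Let $\Sigma$ be a compact set of admissible energies. Almost surely the spectrum of $H_\omega$ in $\Sigma$ is pure point and the corresponding eigenfunctions decay exponentially. Moreover
\begin{equation}\label{eq:dyn}
 \EE\sup_{|f|\le1}\bigl|\langle\delta_i,f(H_\omega)\one_\Sigma(H_\omega)\delta_j\rangle\bigr|\le Ce^{-c|i-j|},\qquad i,j\in\Z,
\end{equation}
where the supremum is over Borel functions, and so includes all $f(E)=e^{-itE}$.
\end{thm}

\begin{proof}
By compactness it suffices to treat one interval $I$ as in Proposition \ref{prop:two}. Let $\mu_{nk}$ be the spectral measure of $H_\omega$ for the pair $\delta_n,\delta_k$. Then $\bar\mu=\sum(1+n^2)^{-1}\mu_{nn}$ is a maximal spectral measure. The densities $d\mu_{nk}/d\bar\mu$ are bounded by $(1+|n|)(1+|k|)$. For $\bar\mu$-almost every $E$ they do not all vanish, and as functions of $n$ they solve $H_\omega u=Eu$.

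For $\bar\mu$-almost every $E\in I$ we thus have a non-zero solution $u$ of at most linear growth. The Fourier coefficients of $1/q$ decay exponentially, so $v=Q^{-1}u$ also has at most linear growth, and $v\in V_{\omega,E}$. Normalise $v$ so that $\|v\|_j\le1+|j|$. By the Borel--Cantelli lemma, almost every $\omega$ lies in only finitely many $\cE_N$. Since $\|v\|_0>0$, Proposition \ref{prop:two} gives $\|v\|_N\le e^{-\delta|N|}$ for large $|N|$. As $|u_N|\le C\|v\|_N$, the solution $u$ decays exponentially. Hence the restriction of $\bar\mu$ to $I$ is carried by eigenvalues. The same argument applies to every eigenfunction with eigenvalue in $I$.

Let $\psi$ run through a real orthonormal basis of eigenfunctions for the range of $\one_I(H_\omega)$. Proposition \ref{prop:two} applies to a fixed multiple of each $Q^{-1}\psi$, and gives
\[ |\psi_0\psi_k|\le Z_k:=C\bigl(\one_{\cE_k}+e^{-\delta|k|}\bigr). \]
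Using $\sum_k\psi_k^2=1$, $\sum_\psi\psi_k^2\le1$ and $\sum_\psi|\psi_k\psi_N|\le1$, we obtain
\[ \sum_\psi|\psi_0\psi_N|=\sum_k\sum_\psi\psi_k^2|\psi_0\psi_N|\le\sum_k\min(Z_N,Z_k). \]
The expectation of the right hand side is at most $C(1+|N|)e^{-\delta|N|}$. This proves (\ref{eq:dyn}) for $i=0$, and the general case follows by translation.
\end{proof}

\section{Exponentially decaying hopping at weak disorder}\label{sec:5}

It remains to find admissible energies. This can be done by inspecting the symbol on a single circle.

\begin{lem}\label{lem:test}
Let $a$ be meromorphic near the annulus $\rho^{-1}\le|z|\le\rho$, where $\rho>1$, with no poles on its boundary. Then $E$ is admissible if, for some $b\in\R$, one of the following holds:
\begin{align}
 \min_{|z|=\rho}|a(z)+b-E|&>\max_{x\in\cA}|x-b|,\label{eq:test1}\\
 \max_{|z|=\rho}|a(z)-b|&<\dist(E-b,\cA).\label{eq:test2}
\end{align}
\end{lem}

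\begin{proof}
In the first case regard $\omega-b$ as a perturbation of $a(\rho S)+b-E$. In the second regard $a(\rho S)-b$ as a perturbation of $\omega+b-E$. In each case the Neumann series converges uniformly in $\omega$.
\end{proof}

\begin{thm}\label{thm:weak}
For every hopping satisfying hypothesis {\rm(1)} there is $\lambda_0>0$ with the following property. Let $\mu$ be any law, other than a point mass, which is supported in an interval of length $2\lambda_0$. Then almost surely $H_\omega$ has pure point spectrum with exponentially decaying eigenfunctions, and {\rm(\ref{eq:dyn})} holds with $\Sigma=\R$.
\end{thm}

\begin{proof}
Let $T$ be the compact interval of real numbers within distance $1$ of the range of $a$ on the unit circle. Since $a$ is analytic and not constant, for each $y\in T$ there is $\rho\in(1,e^\kappa)$ such that $a-y$ has no zero on $|z|=\rho$. By compactness there is $\lambda_0\in(0,1]$ such that every $y\in T$ has such a radius with $\min_{|z|=\rho}|a(z)-y|>\lambda_0$.

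If $\cA\subseteq[b-\lambda_0,b+\lambda_0]$, the spectrum of every $H_\omega$ lies in $b+T$. Each point of $b+T$ satisfies (\ref{eq:test1}), and Theorem \ref{thm:main} applies.
\end{proof}

\begin{rem}
Nothing is assumed about the shape of the symbol on the unit circle. It may have degenerate critical points, and any number of Bloch waves may share the same energy. Band edges and interior thresholds are included.
\end{rem}

\section{A Gaussian type example}\label{sec:6}

If the hopping decays quickly enough, the circle in Lemma \ref{lem:test} can be taken so large that the size of the potential plays no role. The next theorem covers, for instance, $t_k=e^{-\epsilon k^2}$ with any $\epsilon>0$.

\begin{thm}\label{thm:gauss}
In addition to hypothesis {\rm(1)}, suppose that $|t_k|\le Ck^{-\alpha k}$ for $k\ge1$, where $\alpha>2$. Then the conclusions of Theorem \ref{thm:weak} hold for every compactly supported law which is not a point mass.
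\end{thm}

\begin{proof}
The function $g(z)=\sum_{k\ge1}t_kz^k$ is entire, non-constant and of order at most $1/\alpha<1/2$. Wiman's theorem \cite[Chapter 3]{Boas} states that every such function satisfies
\[ \limsup_{\rho\to\infty}\min_{|z|=\rho}|g(z)|=\infty . \]
Since $a(z)=t_0+g(z)+g(1/z)$, the same is true of $a$. Hence every real $E$ satisfies (\ref{eq:test1}) for a suitable $\rho$. Apply Theorem \ref{thm:main} to a compact interval containing the spectra of all the $H_\omega$.
\end{proof}

\section{Hopping with a rational symbol}\label{sec:7}

Our last application includes finite sums of decaying exponentials. It also shows that some energies may genuinely fail to be admissible.

\begin{thm}\label{thm:rat}
In addition to hypotheses {\rm(1)} and {\rm(2)}, suppose that $a$ is rational. Let $D=a(\infty)+\cA$ if $a(\infty)$ is finite, and $D=\emptyset$ otherwise. Then the conclusions of Theorem \ref{thm:main} hold for every compact $\Sigma\subset\R\setminus D$. In particular, if $\cA$ is finite then almost surely the whole spectrum of $H_\omega$ is pure point.
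\end{thm}

\begin{proof}
Take $\rho$ large. If $a(\infty)=\infty$ use (\ref{eq:test1}); otherwise use (\ref{eq:test2}) with $b=a(\infty)$. When $\cA$ is finite so is $D$, and a finite set carries no continuous spectral measure.
\end{proof}

\begin{ex}
Let $t_k=s^{|k|}$ with $0<s<1$, so that
\[ a(z)=\frac{1-s^2}{1+s^2-s(z+z^{-1})},\qquad a(\infty)=0 . \]
Let $\cA=\{0,x\}$, where $x=-(1-s^2)/(1+s^2)$. The sequence
\[ \psi=(1+s^2)\delta_j-s(\delta_{j-1}+\delta_{j+1}) \]
satisfies $a(S)\psi=(1-s^2)\delta_j$. Hence $H_\omega\psi=0$ whenever $(\omega_{j-1},\omega_j,\omega_{j+1})=(0,x,0)$. This pattern almost surely occurs infinitely often, so the point $0\in D$ is an eigenvalue of infinite multiplicity. By Lemma \ref{lem:V} it is not admissible. Thus the finite-dimensional reduction of Section \ref{sec:2} cannot extend to all energies for every exponentially decaying hopping and every strength of disorder.
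\end{ex}

\end{document}
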